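\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mob}{M\ddot{o}b}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}

\title{Conformal Wightman fields and the operator product expansion in every dimension}
\author{Claude}
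\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the operator product expansion from conformal invariance and positivity, in every dimension $d\ge2$. The following two kinds of data turn out to determine each other: (i) reflection positive conformal Schwinger functions with discrete spectrum, and (ii) unitary conformal field theories in the sense of the conformal bootstrap, with chosen generators. No energy bounds or growth conditions on the correlation functions are needed. For a conformal Wightman theory whose spectrum obeys a mild subexponential bound, we show that all composite fields are strictly localizable fields on a common invariant domain, and that Wilson's expansion holds in real time.
\end{abstract}

\tableofcontents

\section{Introduction}

A conformal field theory (CFT) is commonly presented in one of two ways. In the Wightman and Osterwalder--Schrader approaches one gives the correlation functions of some generating fields, perhaps only one. In the conformal bootstrap \cite{Ryc20,KQR21}, as in the theory of vertex algebras, one postulates a field for every state of finite energy, and a convergent operator product expansion (OPE) relating these fields. The second description appears to demand much more than the first. Whether it can be derived from the first is a question that goes back to Wilson's proposal of the OPE \cite{Wil69}. Mack proved that in a conformal Wightman theory the OPE converges on the vacuum \cite{Mac77}, but he assumed the existence of the composite fields and of an asymptotic expansion.

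For chiral theories, Raymond, Tanimoto and Tener \cite{RTT22} constructed the OPE from the Wightman axioms under a hypothesis of uniformly bounded order, which was later removed \cite{CRTT24}. They point out the essential difficulty, which is to show that the coefficients of the expansion are again local fields. Nikolov treated globally conformal invariant theories in higher dimensions \cite{Nik05}. In these cases the correlation functions are rational, and composite fields arise by taking residues. This method is not available when scaling dimensions are arbitrary real numbers.

Our first result, Theorem \ref{thm:equiv}, settles the Euclidean form of the question in every dimension $d\ge 2$. If a reflection positive conformal system of Schwinger functions has positive energy, a unique vacuum and discrete spectrum, then every state of finite energy defines a field. These fields have $n$-point functions for all $n$, and their OPE converges in every ball that is free of other insertions. Discreteness of the spectrum is itself one of the bootstrap axioms, so we obtain an equivalence. The only regularity assumed of the Schwinger functions is continuity.

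Our second result, Theorem \ref{thm:mink}, concerns Minkowski space. Start with a conformal Wightman theory in which the number of states of dimension at most $N$ is $O(\exp N^\beta)$ for some $\beta<1$. (The exponent expected in a theory with a stress tensor is $(d-1)/d$.) Then all composite fields act on a common invariant domain in the original Hilbert space, they commute at spacelike separation, and Wilson's expansion holds between arbitrary vectors of this domain. The test functions are compactly supported and ultradifferentiable, so the fields are strictly localizable in the sense of Jaffe \cite{Jaf67}. We do not prove that they are tempered; see Remark \ref{rem:open}.

Earlier general constructions of composite fields rely on bounded local operators, or on assumptions about the expansion itself. Examples are \cite{WZ72,FH81,Bos05}, and \cite{FJ96,HT25} for nets on the circle. In the opposite direction, the bootstrap axioms give tempered scalar four-point functions \cite{KQR21}, and suitable unitary full vertex operator algebras satisfy the Osterwalder--Schrader axioms \cite{AMT24}. Moriwaki \cite{Mor26} relates higher-dimensional full vertex algebras to correlation functions for which an OPE is one of the axioms.

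We obtain a point field as a limit of shrinking local expressions, an idea taken from \cite{FH81,FJ96}. Here the expressions are polynomials in the generators, and they approximate a given state to arbitrarily high order. In Euclidean space, high order accuracy outweighs the singular normalizations of all the other insertions. At distance $\varepsilon$ from Minkowski space only a fraction proportional to $\varepsilon$ of the order survives. We therefore let the order grow like $1/\varepsilon$, at a cost that is controlled by the spectrum.

Section \ref{sec:two} sets up the two formulations, and Section \ref{sec:euclid} proves that they are equivalent. Section \ref{sec:mink} constructs the fields on Minkowski space. Two lemmas of complex analysis are proved in the appendices. All fields are bosonic.

\section{Two formulations of CFT in dimension $d$}\label{sec:two}

\subsection{The M\"obius group and correlation functions}

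Let $S=\bbR^d\cup\{\infty\}$, and let $\Mob$ be the group generated by the reflections in spheres. We write $\tau_x$ for translations, $\delta_r$ for the dilation $x\mapsto rx$, and $\theta$ for the inversion $x\mapsto x/|x|^2$. The stabilizer $G_0$ of the origin is generated by $\mathrm O(d)$, the dilations, and the maps $\kappa_x=\theta\tau_x\theta$. Note that $\delta_r^{-1}\kappa_x\delta_r=\kappa_{rx}$. Hence for $p\in G_0$ the conjugate $\delta_r^{-1}p\delta_r$ tends to the linear part of $p$ as $r\to0$, locally uniformly in $p$.

The open unit ball is denoted by $B$. A \textbf{ball} is any M\"obius image $B'$ of $B$, and $\theta_{B'}$ is the reflection in its boundary. Throughout, orientation-preserving transformations act linearly on vector spaces, and orientation-reversing ones act antilinearly. Inner products are linear in the first variable.

A \textbf{field space} is a complex vector space $\cE=\bigoplus_{\Delta\ge0}\cE(\Delta)$ with an action of $G_0$ such that $\delta_r=r^\Delta$ on $\cE(\Delta)$. We require $\cE$ to be a union of finite-dimensional invariant subspaces on which the action is continuous. A homogeneous vector fixed by all $\kappa_x$ is \textbf{primary}.

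An \textbf{insertion} at the point $g(0)$ is a pair $[g,e]\in\Mob\times\cE$, modulo the relation $[gp,e]=[g,pe]$ for $p\in G_0$. The group $\Mob$ acts on insertions by left multiplication, and we put $e(x)=[\tau_x,e]$. For primary $e$ this is the usual transformation law of a conformal field. A \textbf{monomial} is a commutative multilinear product of insertions at distinct points. The space spanned by the monomials with all points in $U\subset S$ is denoted by $\cP(U)$. Its elements are called \textbf{polynomials}.

\begin{defn}
A \textbf{correlator system} on $\cE$ is a linear functional $\ip{\,\cdot\,}$ on $\cP(S)$ with $\ip{1}=1$ such that
\begin{enumerate}
\item $\ip{[g_1,e_1]\cdots[g_n,e_n]}$ is continuous in the $g_j$;
\item $\ip{ga}=\ip{a}$ if $g\in\Mob$ preserves orientation, and $\ip{ga}=\overline{\ip a}$ otherwise.
\end{enumerate}
\end{defn}

\subsection{Unitary OPE algebras}

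\begin{defn}
A \textbf{unitary OPE algebra} is a field space $\cV$ with a correlator system that has the following properties.
\begin{enumerate}[{(O}1{)}]
\item The space $\bigoplus_{\Delta<N}\cV(\Delta)$ is finite-dimensional for every $N$. We have $\cV(0)=\bbC\Omega$, where $\Omega$ is fixed by $G_0$ and $\ip{\Omega(x)a}=\ip a$.
\item The form $(u,v)=\ip{\theta v(0)\cdot u(0)}$ is an inner product on $\cV$.
\item For each $a\in\cP(B)$ there are vectors $a_\Delta\in\cV(\Delta)$ such that
\[
\ip{\theta b\cdot a}=\sum_\Delta\ip{\theta b\cdot a_\Delta(0)}
\]
for all $b\in\cP(B)$, with absolute convergence.
\end{enumerate}
\end{defn}

These are the Euclidean axioms of the conformal bootstrap \cite{Ryc20,KQR21}, with the OPE required for products of any number of fields. By covariance, (O3) holds in every ball. Real analyticity and the decomposition into primaries and their derivatives are recovered in Proposition \ref{prop:primary}.

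\subsection{Conformal Schwinger and Wightman theories}

A correlator system on $\cE$ is a \textbf{conformal Schwinger theory} if it satisfies the three axioms (S1)--(S3) below.
\begin{enumerate}[{(S}1{)}]
\item \textbf{Reflection positivity}: the form $(a,b)=\ip{\theta b\cdot a}$ is positive semidefinite on $\cP(B)$.
\item \textbf{Positive energy}: $\norm{\delta_ra}\le\norm a$ for $a\in\cP(B)$ and $0<r<1$.
\end{enumerate}
Let $\cH$ be the resulting Hilbert space, $\ket a$ the class of $a$, and $\Omega=\ket1$. The dilations act as a continuous semigroup $r^D$ of self-adjoint contractions.
\begin{enumerate}[{(S}1{)}]
\setcounter{enumi}{2}
\item \textbf{Vacuum}: $\ker D=\bbC\Omega$.
\end{enumerate}
We write $\cH_{<N}$ and $\cH_{\ge N}$ for spectral subspaces of $D$, and $P_\Delta$ for its eigenprojections. The theory has \textbf{discrete spectrum} if every $\cH_{<N}$ is finite-dimensional.

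For a ball $B'$ and $a\in\cP(B')$ put $\norm a_{B'}=\ip{\theta_{B'}a\cdot a}^{1/2}$. If $B''=\theta_{B'}B'$ is the complementary ball, then
\begin{equation}\label{eq:CS}
|\ip{ab}|\le\norm a_{B'}\norm b_{B''},\qquad a\in\cP(B'),\ b\in\cP(B'').
\end{equation}
Two balls with $\overline{B_1}\subset B_2$ can be made concentric by a M\"obius transformation. So (S2) gives
\begin{equation}\label{eq:mono}
\norm a_{B_2}\le\norm a_{B_1},\qquad a\in\cP(B_1).
\end{equation}
In particular $U(g)\ket a=\ket{ga}$ defines a contraction whenever $g\overline B\subset B$. It depends strongly continuously on $g$. This is the semigroup of L\"uscher and Mack \cite{LM75}.

Now consider tensor fields on $d$-dimensional Minkowski space that satisfy the Wightman axioms \cite{SW64} on a Hilbert space $\cH_W$. Let $\cE$ be the span of their components. The complexified Lorentz group gives an action of $\mathrm{SO}(d)$ on $\cE$, and we let the time reflection $\vartheta$ act by taking adjoints. We speak of a \textbf{conformal Wightman theory} if this action extends to a field space structure for which the Schwinger functions extend to a correlator system. For primary fields this is the weak conformal invariance of \cite{LM75}.

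Let $\Pi$ be the half-space $x^0>0$. Call a polynomial \textbf{time-separated} if the points in each of its monomials have distinct time coordinates. A time-separated $a\in\cP(\Pi)$ defines a vector $\Psi(a)\in\cH_W$, obtained by applying the fields at imaginary times to the vacuum. These vectors are dense, and $(\Psi(a),\Psi(b))=\ip{\vartheta b\cdot a}$ \cite{OS73}. Fix an orientation-preserving $g_0\in\Mob$ with $g_0\Pi=B$.

\begin{prop}\label{prop:wightman}
The Schwinger functions of a conformal Wightman theory satisfy (S1)--(S3), and $\Psi(a)\mapsto\ket{g_0a}$ extends to a unitary $\cH_W\to\cH$.
\end{prop}
\begin{proof}
Axiom (S1) and the last assertion follow from covariance and continuity. Translation by $t>0$ in the time direction acts as the contraction $e^{-tH}$, where $H$ is the Hamiltonian. By covariance, \eqref{eq:mono} therefore holds for internally tangent balls. Between two concentric balls there is a ball tangent to both, which proves (S2).

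Let $h$ be the conjugate by $g_0$ of a time translation so small that $\delta_{1/2}h^{-1}\overline B\subset B$. If $Dv=0$, then
\[
\norm v=\norm{U(\delta_{1/2}h^{-1})e^{-tH}v}\le\norm{e^{-tH}v}.
\]
Hence $Hv=0$, and $v$ is a multiple of the vacuum.
\end{proof}

One direction of our equivalence is easy.

\begin{prop}\label{prop:easy}
A unitary OPE algebra $\cV$ is a conformal Schwinger theory with discrete spectrum. Its Hilbert space is the completion of $\cV$, and $\ket a=\sum_\Delta a_\Delta$.
\end{prop}
\begin{proof}
The spaces $\cV(\Delta)$ are mutually orthogonal, by dilation covariance. For $v\in\cV(\Delta)$, axiom (O3) gives $\ip{\theta b\cdot v(0)}=\overline{\ip{\theta v(0)\cdot b}}=(v,b_\Delta)$. A second application of (O3) gives $\ip{\theta b\cdot a}=\sum_\Delta(a_\Delta,b_\Delta)$. The first identity also shows that $(\delta_rb)_\Delta=r^\Delta b_\Delta$. All assertions now follow from (O1) and (O2).
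\end{proof}

\section{Composite fields and Schwinger functions}\label{sec:euclid}

Fix a conformal Schwinger theory on a field space $\cE$.

\subsection{Regularity of shrinking clusters}

We begin with a bound that replaces the usual assumption of temperedness. The proof uses repeated reflections, in the spirit of \cite{FILS78}.

\begin{lem}\label{lem:bounded}
Let $a_1,\dots,a_m\in\cP(\bbR^d)$, and let $g_1,\dots,g_m\in\Mob$ be such that the points $g_j(0)$ are distinct. Then $\ip{\prod_jg_j\delta_\lambda a_j}$ is bounded as $\lambda\to0$, locally uniformly in the $g_j$.
\end{lem}
\begin{proof}
Say that a sequence of monomials has \emph{$m$ clusters} if it has the form
\[
c_n=\prod_{j=1}^m g_{j,n}\delta_{\lambda_n}a_{j,n},
\]
where $\lambda_n\to0$, the $g_{j,n}$ converge, the \emph{centres} $y_j=\lim_n g_{j,n}(0)$ are distinct, and each $a_{j,n}$ converges to a monomial in $\cP(\bbR^d)$. Convergence of monomials means convergence of the group elements, with fixed labels in $\cE$. By compactness it suffices to prove that $\ip{c_n}$ is bounded for every such sequence. We use induction on $m$. For $m=1$ we have $|\ip{c_n}|=|\ip{a_{1,n}}|$.

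Let $m\ge2$. After a M\"obius transformation the centres are finite. Put $y_{j,n}=g_{j,n}(0)$. The maps $\delta_{\lambda_n}^{-1}\tau_{-y_{j,n}}g_{j,n}\delta_{\lambda_n}$ converge to linear maps. Absorbing them into $a_{j,n}$, we may assume that $g_{j,n}=\tau_{y_{j,n}}$. Choose $R$ so that all points of the $a_{j,n}$ lie in $|x|<R-1$ for large $n$.

Choose a unit vector $u$ such that the numbers $u\cdot y_j$ are distinct and, for each $i$, the numbers
\begin{equation}\label{eq:generic}
u\cdot(y_j-y_i)/|y_j-y_i|^2,\qquad j\ne i,
\end{equation}
are distinct. This excludes only finitely many hyperplanes. A hyperplane orthogonal to $u$ divides the centres into groups of sizes $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$. By \eqref{eq:CS} it suffices to bound $\norm{c_n'}_{B'}$, where $B'$ is one of the two half-spaces and $c'_n$ is the part of $c_n$ lying in $B'$. We may assume that $u$ points into $B'$. Let $k$ be the number of centres in $B'$.

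If $k=1$, apply \eqref{eq:mono} with the ball of radius $R\lambda_n$ about $y_{j,n}$. This gives $\norm{c'_n}_{B'}\le\norm{a_{j,n}}_{\delta_RB}$, which is bounded.

If $k\ge2$, let $y_i$ be the centre in $B'$ closest to the hyperplane. Among the closed balls with midpoint $y_i+tu$ and radius $t>0$, take the smallest that contains all $k$ centres. It lies inside $B'$. By \eqref{eq:generic}, its boundary contains $y_i$ and exactly one other centre $y_l$. For large $n$ perform the same construction with the points $y_{j,n}$, and then increase the radius by $R\lambda_n$. The resulting balls $B_n$ converge, contain the points of $c'_n$, and have closure in $B'$. By \eqref{eq:mono},
\[
\norm{c_n'}_{B'}^2\le\ip{\theta_{B_n}c_n'\cdot c_n'}.
\]
Each of the $k-2$ interior centres gives two clusters on the right. For $j\in\{i,l\}$ we have $\theta_{B_n}\tau_{y_{j,n}}\delta_{\lambda_n}=\tau_{y_{j,n}}\delta_{\lambda_n}\sigma_n$, where $\sigma_n$ converges to the reflection in a hyperplane at distance $R$ from the origin. So this cluster and its mirror image form a single cluster, with monomial $\sigma_na_{j,n}\cdot a_{j,n}$. There are $2k-2\le m-1$ clusters in all, and the induction hypothesis applies.
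\end{proof}

\begin{lem}\label{lem:small}
In Lemma \ref{lem:bounded}, suppose that $a_1\in\cP(B)$ and $\ket{a_1}\in\cH_{\ge N}$. Then $\ip{\prod_jg_j\delta_\lambda a_j}=O(\lambda^N)$, locally uniformly in the $g_j$.
\end{lem}
\begin{proof}
Apply \eqref{eq:CS} to $B'=g_1\delta_\rho B$, with $\rho$ small and fixed. The first factor is $\norm{(\lambda/\rho)^D\ket{a_1}}=O(\lambda^N)$. The square of the second is a correlation function of $2m-2$ shrinking clusters, and is bounded by Lemma \ref{lem:bounded}.
\end{proof}

\subsection{M\"obius covariance for finite-energy vectors}

Assume from now on that the spectrum is discrete. Put $\cV(\Delta)=\ker(D-\Delta)$ and $\cV=\bigoplus_\Delta\cV(\Delta)$. For $v\in\cV$ and $g\in\Mob$ with $g(0)\in B$, define
\[
\ket{g,v}=U(g\delta_r)r^{-D}v .
\]
This makes sense for small $r$ and does not depend on $r$.

\begin{lem}\label{lem:action}
The formula $pv=\ket{p,v}$, $p\in G_0$, makes $\cV$ a field space. Moreover $\ket{gp,v}=\ket{g,pv}$.
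\end{lem}
\begin{proof}
Let $v\in\cV(\Delta)$ and $0<s\le1$. From the definition, $pv=s^{D-\Delta}\ket{\delta_s^{-1}p\delta_s,v}$. The last vector is bounded as $s\to0$, so $P_{\Delta'}pv=0$ for $\Delta'>\Delta$. Thus $p$ preserves each finite-dimensional space $\cH_{<N}$, and its action there is continuous in $p$. For small $r$, and $s$ small in terms of $r$, we have
\[
r^{-D}pv=U(\delta_r^{-1}p\delta_s)s^{-D}v.
\]
Applying $U(g\delta_r)$ gives $\ket{g,pv}=\ket{gp,v}$. For $g\in G_0$ this is the group law.
\end{proof}

The map $e\mapsto\ket{e(0)}$ from $\cE$ to $\cV$ commutes with $G_0$. By \eqref{eq:CS}, its kernel consists of the fields all of whose correlation functions vanish. We discard such fields and regard $\cE$ as a subspace of $\cV$.

\subsection{Correlation functions of composite fields}

Let $v\in\cV(\Delta)$ and $N>\Delta$. An \textbf{$N$-approximant} of $v$ is a polynomial $a\in\cP(B)$ in the fields of $\cE$ such that
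\[
\ket a-v\in\cH_{\ge N}.
\]
Approximants exist for every $N$. Indeed, the vectors $\ket a$ form a dense subspace of $\cH$, so their projections fill the finite-dimensional space $\cH_{<N}$.

Consider a list $X=((g_1,v_1),\dots,(g_m,v_m))$, where $v_j\in\cV(h_j)$ and the points $g_j(0)$ are distinct. Put $|X|=\sum_jh_j$. Given $N$-approximants $a_j$ of the $v_j$, set
\[
X_\lambda=\prod_{j}\lambda^{-h_j}g_j\delta_\lambda a_j ,
\]
where $\lambda$ runs through sufficiently small powers of $\frac12$.

\begin{prop}\label{prop:limit}
For $N>|X|$ the limit $\ip X=\lim_{\lambda\to0}\ip{X_\lambda}$ exists, locally uniformly in the $g_j$. If all $g_j(0)$ lie in $B$ and $N>2|X|$, then $\ket X=\lim_{\lambda\to0}\ket{X_\lambda}$ exists in $\cH$. Neither limit depends on $N$ or on the approximants. For lists with points in $B$ we have
\begin{equation}\label{eq:RP}
\ip{\theta Y\cdot X}=(\ket X,\ket Y).
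\end{equation}
If $X$ has the single entry $(g,v)$, then $\ket X=\ket{g,v}$.
\end{prop}
\begin{proof}
Two $N$-approximants of the same vector differ by a polynomial whose class lies in $\cH_{\ge N}$. Changing one factor at a time and using Lemma \ref{lem:small}, we see that a change of approximants changes $\ip{X_\lambda}$ by $O(\lambda^{N-|X|})$. Now $2^{h_j}\delta_{1/2}a_j$ is again an $N$-approximant of $v_j$, and this change of approximants turns $X_\lambda$ into $X_{\lambda/2}$. Hence
\[
\ip{X_\lambda}-\ip{X_{\lambda/2}}=O(\lambda^{N-|X|}).
\]
This proves convergence and independence of the choices.

Next, let $X'_\lambda$ be formed with other $N$-approximants. Expanding $\norm{\ket{X_\lambda}-\ket{X'_\lambda}}^2$ gives four terms, two with each sign. Each is $\ip{(\theta X\cdot X)_\lambda}$ for some choice of approximants, so their signed sum is $O(\lambda^{N-2|X|})$. As before, $\ket{X_\lambda}$ converges to a limit that is independent of the choices. Equation \eqref{eq:RP} follows by passing to the limit. Finally,
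\[
\lambda^{-h}\ket{g\delta_\lambda a}=U(g\delta_r)\,\lambda^{-h}(\lambda/r)^D\ket a\longrightarrow U(g\delta_r)r^{-h}v .\qedhere
\]
\end{proof}

\subsection{From Schwinger functions to OPE algebras and back}

A $G_0$-invariant subspace $\cE$ of a unitary OPE algebra \textbf{generates} it if the vectors $\ket a$, for polynomials $a\in\cP(B)$ in the fields of $\cE$, are dense.

\begin{thm}\label{thm:equiv}
Let $d\ge2$. For every conformal Schwinger theory with discrete spectrum, the limits $\ip X$ make $\cV$ a unitary OPE algebra whose correlation functions extend the given ones. This construction and restriction are mutually inverse, up to isomorphism, between
\begin{enumerate}
\item conformal Schwinger theories with discrete spectrum, with identically vanishing fields discarded;
\item unitary OPE algebras equipped with a generating subspace.
\end{enumerate}
In particular, every conformal Wightman theory with discrete spectrum generates a unitary OPE algebra.
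\end{thm}
\begin{proof}
The limits $\ip X$ inherit symmetry and multilinearity from $\ip{X_\lambda}$, and we extend them additively to inhomogeneous vectors. They are continuous by local uniform convergence. They are covariant under left multiplication of all the $g_j$, because each $\ip{X_\lambda}$ is.

We must check that $\ip X$ depends on an entry $(g,v)$ only through the insertion $[g,v]$. By covariance we may assume that $g(0)\in B$ and that all other points lie outside $\overline B$. Then \eqref{eq:RP} expresses $\ip X$ as the inner product of $\ket{g,v}$ with a vector determined by the other entries. The claim follows from Lemma \ref{lem:action}. We have thus defined a correlator system on $\cV$.

For $e\in\cE(\Delta)$, the monomial $e(0)$ is an $N$-approximant for every $N$, and $\lambda^{-\Delta}\delta_\lambda e(0)=e(0)$. So the original correlation functions are unchanged. Likewise $1$ is an approximant of $\Omega$, which gives (O1). Axiom (O2) follows from \eqref{eq:RP}, since $\ket{v(0)}=v$. For a polynomial $a\in\cP(B)$ in the fields of $\cV$, put $a_\Delta=P_\Delta\ket a$. Then \eqref{eq:RP} gives
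\[
\ip{\theta b\cdot a}=\sum_\Delta(P_\Delta\ket a,\ket b)=\sum_\Delta\ip{\theta b\cdot a_\Delta(0)},
\]
and the sum converges absolutely by the Cauchy--Schwarz inequality. This is (O3). By construction $\cE$ generates $\cV$.

Conversely, let $\cE$ generate a unitary OPE algebra $\cV'$. By Proposition \ref{prop:easy}, restriction to $\cE$ gives a conformal Schwinger theory with the same Hilbert space and the same operators $U(g)$. Its field space of finite-energy vectors is therefore $\cV'$. Apply Lemma \ref{lem:small} in the Schwinger theory $\cV'$, to the differences $v_j(0)-a_j$. It shows that $\ip{X_\lambda}$ converges to the correlation function $\ip{\prod_j[g_j,v_j]}$ of $\cV'$. So the construction recovers $\cV'$. The last assertion follows from Proposition \ref{prop:wightman}.
\end{proof}

\begin{prop}\label{prop:primary}
In a unitary OPE algebra the correlation functions are real analytic, and every field is a finite sum of derivatives of primary fields.
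\end{prop}
\begin{proof}
On each $\cH_{<N}$ write $\kappa_x=\exp(x\cdot K)$. The relation $\delta_r^{-1}\kappa_x\delta_r=\kappa_{rx}$ shows that $K_\mu$ lowers dimension by one. Put $\partial_\mu=-K_\mu^*$. For $x\in B$, translation invariance gives $(\ket{v(x)},u)=(v,\kappa_{-x}u)$. Thus for homogeneous $v$,
\[
\ket{v(x)}=\sum_k(x\cdot\partial)^kv/k!
\]
is an orthogonal decomposition, and its $k$-th term has norm at most $C(2|x|)^k$. Together with \eqref{eq:CS} and covariance, this shows that $(\partial_\mu v)(x)$ is the derivative of $v(x)$ in all correlation functions. It also shows that their $k$-th derivatives in any one coordinate are bounded by $C^{k+1}k!$, locally uniformly. Such functions are real analytic \cite{Bro62}. Finally, $\cV(\Delta)$ is the orthogonal sum of its primary vectors and $\sum_\mu\partial_\mu\cV(\Delta-1)$.
\end{proof}

\begin{rem}
Theorem \ref{thm:equiv} applies to scaling limits of reflection positive lattice models. For instance, suppose that the spin correlation functions of the critical three-dimensional Ising model converge to a conformal Schwinger theory with discrete spectrum. Then all the other fields that the bootstrap postulates exist, together with their crossing equations. No separate scaling limit has to be constructed for them.
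\end{rem}

\section{Composite fields on Minkowski space}\label{sec:mink}

Fix a conformal Wightman theory with discrete spectrum, and let $\cV$ be its OPE algebra. Let
\[
0=\Delta_0<\Delta_1<\Delta_2<\cdots
\]
enumerate the union of the spectrum of $D$ and the non-negative integers, without multiplicity. The integers are included so that $\Delta_k\le k$. We will assume that
\begin{equation}\label{eq:sum}
\sum_{k\ge1}\frac1{k\Delta_k}<\infty .
\end{equation}
This holds if $\log\dim\cH_{<N}=O(N^\beta)$ with $0<\beta<1$, since then $\Delta_k\ge c(\log k)^{1/\beta}$.

Our test function space $\cJ(\bbR^M)$ consists of those $f\in C_c^\infty(\bbR^M)$ for which
\[
\norm f_s=\norm f_\infty+\sup_{k\ge1}\ \sup_{|\alpha|=k}\frac{\norm{\partial^\alpha f}_\infty}{(s\,k\Delta_k)^k}
\]
is finite for every $s>0$. Continuity always refers to these norms, on functions supported in a fixed compact set. Under \eqref{eq:sum} this space contains bump functions of arbitrarily small support and is dense in $C_c^\infty$; see Appendix \ref{app:ultra}.

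The representation of $\mathrm{SO}(d)$ on $\cV(\Delta)$ extends to $\mathrm{SO}(d,\bbC)$, and so gives a representation of the connected Lorentz group.

\begin{thm}\label{thm:mink}
Consider a conformal Wightman theory in dimension $d\ge2$ whose spectrum is discrete and satisfies \eqref{eq:sum}. There are a dense Poincar\'e invariant subspace $\cD\subset\cH_W$ containing the vacuum, and operators $v(f)\colon\cD\to\cD$ that are bilinear in $v\in\cV$ and $f\in\cJ(\bbR^d)$, with the following properties.
\begin{enumerate}
\item For $\chi\in\cD$ the vector $v(f)\chi$ is continuous in $f$, and $(\vartheta v)(\bar f)\subset v(f)^*$.
\item The fields are Poincar\'e covariant.
\item If the supports of $f$ and $g$ are spacelike separated, then $u(f)$ and $v(g)$ commute for all $u,v\in\cV$.
\item The Schwinger functions of these fields are the correlation functions of $\cV$. Products of fields from $\cE$ act on the vacuum as in the original theory.
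\item \textup{(Wilson's expansion.)} Let $\varphi_1,\dots,\varphi_n\in\cE$, $n\ge2$, be homogeneous of total dimension $\sigma$, and let $h\in\cJ(\bbR^{dn})$. There are vectors $w_\Delta\in\cV(\Delta)$ such that
\begin{multline*}
\iint f(x)h(\xi)\,\big(\varphi_1(x+\mu\xi_1)\cdots\varphi_n(x+\mu\xi_n)\chi,\chi'\big)\,dx\,d\xi\\
=\sum_{\Delta<N}\mu^{\Delta-\sigma}\,(w_\Delta(f)\chi,\chi')+O(\mu^{N-\sigma})
\end{multline*}
as $\mu\searrow0$, for all $N$, all $f\in\cJ(\bbR^d)$ and all $\chi,\chi'\in\cD$.
\end{enumerate}
\end{thm}

There is no restriction in (5) on the causal relations among the points, or between these points and the fields that create $\chi$ and $\chi'$.

\subsection{Analytic continuation}

A \textbf{gap function} on $\bbR^M$ is a positively homogeneous superadditive function $\gamma$ with $|\gamma(y)|\le K|y|$ for some $K\ge1$. Its \textbf{tube} is the convex set $\{\zeta\in\bbC^M:\gamma(\im\zeta)>0\}$. Each coordinate of $\bbC^M$ is designated as a time or a space coordinate. A point is \textbf{Euclidean} if its time coordinates are imaginary and its space coordinates are real. We require that $\gamma(\eta)>0$ for some $\eta$ whose space coordinates vanish. A holomorphic function on a convex open set that contains Euclidean points is determined by its values at these points.

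A holomorphic function $F$ on the tube is \textbf{moderate} if for every $R$ there is a constant $C$ such that, for all $k\ge1$,
\begin{equation}\label{eq:moderate}
\norm{F(\zeta)}\le C^k\qquad\text{whenever }|\zeta|\le R\text{ and }\gamma(\im\zeta)\ge C/\Delta_k .
\end{equation}
It suffices to check this for large $k$, since enlarging $C$ makes the condition empty for small $k$. By Lemma \ref{lem:bv}, moderate functions have boundary values on $\cJ$.

Put $\ell(y)=y^0-|\mathbf y|$ for $y=(y^0,\mathbf y)\in\bbR^d$. We use two gap functions. The first is
\[
\gamma_m(y_1,\dots,y_m)=\min_{1\le j\le m}\ell(y_j-y_{j-1}),\qquad y_0=0,
\]
whose tube we denote by $T_m$. The second describes a cluster of $n$ points in place of one of the $m$ points:
\[
\tilde\gamma(y,y')=\min\big\{\gamma_m(y)-2|y'|,\ \ell(y'_2-y'_1),\ \dots,\ \ell(y'_n-y'_{n-1})\big\}.
\]
Let $(z,\xi)$ lie in the tube of $\tilde\gamma$, let $0<\mu\le1$, and replace one entry $z_j$ by $z_j+\mu\xi_1,\dots,z_j+\mu\xi_n$. The resulting point lies in $T_{m+n-1}$. The gaps inside the cluster are at least $\mu\tilde\gamma$, and the other gaps are at least $\tilde\gamma$. We call this the \textbf{cluster substitution}.

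We recall two consequences of the Wightman axioms. For fields in $\cE$, the vector $\Psi(\varphi_1(z_1)\cdots\varphi_m(z_m))=\varphi_1(z_1)\cdots\varphi_m(z_m)\Omega$ is holomorphic on $T_m$. By temperedness \cite[Ch.~2]{SW64}, there is a $q$ such that
\begin{equation}\label{eq:tempered}
\norm{\Psi(\varphi_1(z_1)\cdots\varphi_m(z_m))}\le C_R\,\gamma_m(\im z)^{-q},\qquad|z|\le R.
\end{equation}
Secondly, on bounded sets each Schwinger function of fields in $\cE$ is bounded by a power of the inverse minimal distance between the points. This follows from \eqref{eq:tempered}, after a rotation that makes all time differences comparable to the corresponding distances.

For a polynomial $a\in\cP(\Pi)$ in the fields of $\cV$, define $\Psi(a)\in\cH_W$ to be the vector corresponding to $\ket{g_0a}$. We identify $x\in\bbR^d$ with the Euclidean point $(ix^0,\mathbf x)$.

\begin{prop}\label{prop:tube}
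For $v_1,\dots,v_m\in\cV$, the function $\Psi(v_1(z_1)\cdots v_m(z_m))$ extends from the Euclidean points to a moderate holomorphic function on $T_m$. If the cluster substitution is made in the arguments of $n$ consecutive fields belonging to $\cE$, then for some $q$ the function $\mu^q\Psi$ is moderate in $(z,\xi)$, with constants independent of $\mu\in(0,1]$.
\end{prop}
\begin{proof}
We prove both statements together. Let $\zeta$ stand for $z$ or $(z,\xi)$, and $\gamma$ for the corresponding gap function. In the first case put $\mu=1$. The index $j$ runs over the fields outside the cluster, and we may assume that $v_j\in\cV(h_j)$. Fix $R$, and let $R'$, $c$ and $Q$ be given by Lemma \ref{lem:prop}. The constants $C$ and $q$ below do not depend on $k$, $\lambda$ or $\mu$, and $q$ does not depend on $R$.

\emph{Step 1: approximants of controlled size.} The time-separated polynomials give a dense subspace of $\cH$. So there is a time-separated $a_j\in\cP(B)$, in the fields of $\cE$, with $P_{h_j}\ket{a_j}=v_j$. For $k$ with $\Delta_k>2\sum_jh_j$ we apply Richardson extrapolation, and set
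\[
a_{j,k}=\prod_{i<k,\ \Delta_i\ne h_j}\frac{\delta_{1/2}-2^{-\Delta_i}}{2^{-h_j}-2^{-\Delta_i}}\;a_j .
\]
This is a $\Delta_k$-approximant of $v_j$. The denominators are bounded away from zero. Hence $a_{j,k}$ is a linear combination of the $\delta_{2^{-l}}a_j$ with $0\le l<k$, and the absolute values of its coefficients sum to at most $C^k$. Note that its degree does not depend on $k$.

Put $\varepsilon=C_1/\Delta_k$, where $C_1$ is fixed in Step 3, and take $k$ so large that $\varepsilon\le1$. Let $\lambda\le\varepsilon/16$ be a power of $\frac12$. Define $\Psi_\lambda(\zeta)$ by replacing each $v_j(z_j)$ by the translate by $z_j$ of $\lambda^{-h_j}\delta_\lambda a_{j,k}$, with the factors of each monomial ordered by imaginary time. This involves only fields from $\cE$.

\emph{Step 2: two estimates.} Suppose that $\gamma(\im\zeta)>\varepsilon/4$. The gaps inside an approximant are at least a constant times $2^{-k}\lambda$. Those inside the cluster are at least $\mu\varepsilon/4$, and all others are at least $\varepsilon/4-2\lambda\ge2\lambda$. So $\Psi_\lambda$ is holomorphic in this region, and \eqref{eq:tempered} gives
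\begin{equation}\label{eq:crude}
\norm{\Psi_\lambda(\zeta)}\le C^k(\mu\lambda)^{-q},\qquad|\zeta|<R',\quad\gamma(\im\zeta)>\varepsilon/4 .
\end{equation}

Now let $\zeta$ lie in the Euclidean set $Q$, on which $\gamma\ge1$. Changing one approximant at a time, we write $\Psi_\lambda-\Psi_{\lambda/2}$ as a sum of vectors $\Psi(A_j)$. The polynomial $A_j$ has at $z_j$ the factor $\lambda^{-h_j}\delta_\lambda b_j$, where
\[
b_j=a_{j,k}-2^{h_j}\delta_{1/2}a_{j,k},\qquad\ket{b_j}\in\cH_{\ge\Delta_k},\qquad\norm{b_j}\le C^k .
\]
Apply \eqref{eq:CS} to $\norm{\Psi(A_j)}^2=\ip{\vartheta A_j\cdot A_j}$, using the ball of radius $\frac12$ about $z_j$. This ball contains only the factor just described, whose norm is at most $\lambda^{-h_j}(2\lambda)^{\Delta_k}C^k$. The squared norm of the remaining factors is a linear combination of Schwinger functions of fields in $\cE$. Their degrees are bounded, their points lie in a bounded set at mutual distances at least a constant times $2^{-k}\mu\lambda$, and the coefficients have absolute sum at most $C^k\lambda^{-q}$. Since $2^{\Delta_k}\le2^k$, after enlarging $C$ and $q$ we obtain
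\begin{equation}\label{eq:fine}
\norm{\Psi_\lambda(\zeta)-\Psi_{\lambda/2}(\zeta)}\le C^k(\mu\lambda)^{-q}\lambda^{\Delta_k/2},\qquad\zeta\in Q .
\end{equation}

\emph{Step 3: convergence.} Choose $C_1=2(q+1)/c$. By \eqref{eq:crude}, \eqref{eq:fine} and Lemma \ref{lem:prop},
\[
\norm{\Psi_\lambda(\zeta)-\Psi_{\lambda/2}(\zeta)}\le C^k(\mu\lambda)^{-q}\lambda^{c\varepsilon\Delta_k/2}=C^k\mu^{-q}\lambda
\]
for $|\zeta|\le R$ and $\gamma(\im\zeta)\ge\varepsilon$. So $\Psi_\lambda$ converges uniformly on this convex set. The largest admissible $\lambda$ is at least $\varepsilon/32\ge C_1/(32k)$. Using \eqref{eq:crude} for that value, we see that the limit is bounded by $C^k\mu^{-q}$, with a larger $C$.

By Proposition \ref{prop:limit}, the limit has the required values at Euclidean points. Hence the limits for different large $k$ and $R$ agree where they overlap. They define a holomorphic function on the whole tube, and the bound just proved is \eqref{eq:moderate}.
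\end{proof}

\subsection{The field operators}

\begin{proof}[Proof of Theorem \ref{thm:mink}, (1)--(4)]
For a word $\mathbf v=(v_1,\dots,v_m)$ and $F\in\cJ(\bbR^{dm})$, let $\Psi(\mathbf v,F)$ be the boundary value provided by Proposition \ref{prop:tube} and Lemma \ref{lem:bv}. Let $\cD$ be the span of these vectors and $\Omega$. For words in $\cE$ they are the original Wightman vectors, so $\cD$ is dense.

Put $W(\mathbf v,z)=(\Psi(v_1(z_1)\cdots v_m(z_m)),\Omega)$. For a word $\mathbf u=(u_1,\dots,u_l)$ put $\mathbf u^\dagger=(\vartheta u_l,\dots,\vartheta u_1)$. Let $e_0$ be the unit vector in the time direction. Then
\begin{equation}\label{eq:inner}
\big(\Psi(v_1(z_1)\cdots),\Psi(u_1(w_1)\cdots)\big)=W\big(\mathbf u^\dagger\mathbf v,(\bar w_l,\dots,\bar w_1,z_1,\dots,z_m)+ite_0\big)
\end{equation}
whenever $\ell(te_0-\im w_l)>0$, where the shift is applied to every point. Indeed, this holds at Euclidean points by \eqref{eq:RP} and translation invariance, and both sides are holomorphic in $(z,\bar w)$. Let the imaginary parts and $t$ tend to zero. With $G^\dagger(x_1,\dots,x_l)=\overline{G(x_l,\dots,x_1)}$, we get
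\[
(\Psi(\mathbf v,F),\Psi(\mathbf u,G))=(\Psi(\mathbf u^\dagger\mathbf v,G^\dagger\otimes F),\Omega).
\]
Define $v(f)\Psi(\mathbf v,F)=\Psi((v,\mathbf v),f\otimes F)$. By the last identity, this rule is adjoint to the rule for $(\vartheta v)(\bar f)$. Since $\cD$ is dense, both are well defined. Continuity follows from Lemma \ref{lem:bv}. This proves (1), and (4) holds by construction.

The vectors $\Psi$ inherit covariance under real translations from the $\Psi_\lambda$. The differential equations expressing $\mathrm{SO}(d)$ invariance hold for $W$ at Euclidean points, and hence on the whole tube. Their complex linear combinations include the equations of Lorentz invariance. So the inner products \eqref{eq:inner} are Lorentz invariant. Pairing with the vectors of words in $\cE$, which are covariant and span a dense subspace, proves (2).

For locality we adapt an argument of Jost \cite{Jos65}. Let $W'$ be the function obtained from $W$ by exchanging the $j$-th and $(j+1)$-st fields together with their arguments, and let $T_m'$ be its domain. Consider a point $z$ with $\im z_i=t_ie_0$, where
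\[
0<t_1<\dots<t_j=t_{j+1}<\dots<t_m,
\]
and suppose that $x=z_{j+1}-z_j$ is spacelike. Choose the first space axis along $\mathbf x$, so that $x^1>|x^0|$. Let $\rho$ be the Euclidean rotation
\[
(z^0,z^1)\mapsto(z^0\cos\alpha+iz^1\sin\alpha,\ z^1\cos\alpha+iz^0\sin\alpha).
\]
Then $\im\rho x=\sin\alpha\,(x^1,x^0,0,\dots,0)$. For small $\alpha>0$ it follows that $\rho z\in T_m$ and $\rho^{-1}z\in T'_m$. The same holds for the Euclidean point obtained from $z$ by deleting the real parts of the time coordinates.

Consider the four functions
\[
W(\mathbf v,\cdot),\qquad W(\rho\mathbf v,\rho\,\cdot),\qquad W'(\rho^{-1}\mathbf v,\rho^{-1}\cdot),\qquad W'(\mathbf v,\cdot).
\]
Any two consecutive ones have convex domains with common Euclidean points, where both equal the same correlation function of $\cV$. So they agree on the intersection of their domains. The two middle functions are holomorphic near $z$. Thus $W$ and $W'$ extend continuously to such points, and have the same values there. Integrate against a test function supported where $x_{j+1}-x_j$ is spacelike, and let the $t_i$ tend to zero using Lemma \ref{lem:bv}. This proves (3).
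\end{proof}

\subsection{Wilson's expansion}

\begin{proof}[Proof of Theorem \ref{thm:mink}, (5)]
We may assume that $N>0$ is not one of the $\Delta_i$. Consider a function $W$ in which the fields $\varphi_1,\dots,\varphi_n$ occur consecutively, among arbitrary fields of $\cV$. Let $G_\mu(z,\xi)$ be $\mu^\sigma W$ after the cluster substitution at $z_j$. The left side of (5) is a finite sum of boundary values of such functions $\mu^{-\sigma}G_\mu$.

At a Euclidean point we have $G_\mu=\ip{b\cdot\tau_{z_j}\delta_\mu a(\xi)}$, where $a(\xi)=\varphi_1(\xi_1)\cdots\varphi_n(\xi_n)$ and $b$ is the product of the other fields. Put $w_\Delta(\xi)=r^{-\Delta}P_\Delta\ket{\delta_ra(\xi)}$ for small $r$. By (O3), for small $\mu$,
\begin{equation}\label{eq:euclidOPE}
G_\mu=\sum_\Delta\mu^\Delta\ip{b\cdot w_\Delta(\xi)(z_j)} .
\end{equation}

Let $L$ be the operator $(LG)_\mu=G_{\mu/2}$, and put $A_k=\prod_{i<k}(L-2^{-\Delta_i})$. Fix $R$, and take $R'$, $c$ and $Q$ from Lemma \ref{lem:prop}. On $Q$ we have
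\[
|(A_kG)_\mu|\le C^k\mu^{\Delta_k},\qquad0<\mu\le1 .
\]
For $\mu$ below a fixed constant this follows from \eqref{eq:CS}, because $A_k$ removes all dimensions less than $\Delta_k$. For the remaining $\mu$ it follows from the boundedness of $G$ on $Q$ and from $\Delta_k\le k$. On the other hand, Proposition \ref{prop:tube} gives $|(A_kG)_\mu|\le C^k\mu^{-q}$ for $|\zeta|<R'$ and $\tilde\gamma(\im\zeta)\ge C_0/\Delta_k$. Choose $C_1\ge4C_0$ with $cC_1\ge q+N$. For large $k$, Lemma \ref{lem:prop} yields
\begin{equation}\label{eq:rec}
|(A_kG)_\mu|\le C^k\mu^N,\qquad|\zeta|\le R,\quad\tilde\gamma(\im\zeta)\ge C_1/\Delta_k .
\end{equation}

We now remove the factors of $A_k$ one at a time. Any product of these factors, applied to $G$, is bounded by $C^k$ for $\mu\in[\frac12,1]$. Suppose that a sequence $(g_l)$ satisfies $g_{l+1}-\omega g_l=u_l$, where $\omega=2^{-\Delta_i}$ and $|u_l|\le A2^{-lN}$. If $\Delta_i>N$, then
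\[
g_l=\omega^lg_0+\sum_{p<l}\omega^{l-1-p}u_p,\qquad\text{so}\qquad|g_l|\le(|g_0|+C_NA)2^{-lN},
\]
with $C_N$ independent of $i$. Apply this along the sequences $\mu=s2^{-l}$, for $s\in(\frac12,1]$. We find that \eqref{eq:rec} remains true, with a larger $C$, when $A_k$ is replaced by $\prod_{\Delta_i<N}(L-2^{-\Delta_i})$.

The number of remaining factors is independent of $k$. For each of them we use instead
\[
g_l=\omega^l\Big(g_0+\sum_{p\ge0}\omega^{-1-p}u_p\Big)-\sum_{p\ge l}\omega^{l-1-p}u_p ,
\]
in which the last sum is $O(A2^{-lN})$. Since the numbers $2^{-\Delta_i}$ are distinct, we obtain
\begin{equation}\label{eq:expansion}
\Big|G_\mu-\sum_{\Delta_i<N}\mu^{\Delta_i}c_i\Big|\le C^k\mu^N,\qquad|c_i|\le C^k,
\end{equation}
on the set in \eqref{eq:rec}. The $c_i$ are holomorphic in $\zeta$. By \eqref{eq:euclidOPE} they equal $\ip{b\cdot w_{\Delta_i}(\xi)(z_j)}$ at Euclidean points, so they do not depend on $s$, $k$ or $R$. Thus the $c_i$ are moderate, and so is $\mu^{-N}$ times the remainder in \eqref{eq:expansion}, uniformly in $\mu$.

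It remains to identify the coefficients. Take the case in which $b$ is a single field $(\vartheta u)(z_1)$ with $u\in\cV(\Delta)$, and fix $z_1$ and $z_2$ on the imaginary time axis with large gaps. The pairing $\ip{(\vartheta u)(z_1)\,w(z_2)}$ is nondegenerate on $\cV(\Delta)$. Indeed, by covariance its value at $u=w$ is $\norm{pw}^2$ for some $p\in G_0$. Hence $w_\Delta(\xi)$ extends to a moderate $\cV(\Delta)$-valued function on the tube defined by $\ell(\im(\xi_{i+1}-\xi_i))>0$ for all $i$.

In the general case, $c_i$ is therefore the function $W$ with the field $w_{\Delta_i}(\xi)$ inserted at $z_j$, since the two agree at Euclidean points. Let $w_\Delta$ be the boundary value of $w_\Delta(\xi)$ on $h$. Taking boundary values in \eqref{eq:expansion} by Lemma \ref{lem:bv} proves (5).
\end{proof}

\begin{rem}\label{rem:open}
Two questions are left open. We do not know whether the composite fields of Theorem \ref{thm:mink} always extend to Schwartz test functions. Nor do we show that an arbitrary unitary OPE algebra comes from a Wightman theory, which is the problem studied in \cite{KQR21}. What follows from our results is that, under \eqref{eq:sum}, temperedness of one generating family makes every field of the OPE algebra strictly localizable.
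\end{rem}

\appendix

\section{Propagation of smallness}

The important feature of the next lemma is that the exponent is linear in $\varepsilon$.

\begin{lem}\label{lem:prop}
Let $\gamma$ be a gap function and $R>0$. There are $R'>R$, $c>0$, and a compact set $Q$ of Euclidean points on which $|\zeta|<R'$ and $\gamma(\im\zeta)\ge1$, with the following property. Let $0<\varepsilon\le1$ and $0<\rho\le1$. Let $F$ be a holomorphic function with values in a Banach space, defined on
\[
\{\zeta:|\zeta|<R',\ \gamma(\im\zeta)>\varepsilon/4\}.
\]
If $\norm F\le A$ everywhere and $\norm F\le A\rho$ on $Q$, then
\[
\norm{F(\zeta)}\le A\rho^{c\varepsilon}\qquad\text{for }|\zeta|\le R,\quad\gamma(\im\zeta)\ge\varepsilon.
\]
\end{lem}
\begin{proof}
We may take $A=1$. Put $R_1=2R+1$. Choose $\eta$ with vanishing space coordinates such that $\gamma(\eta)\ge K(6R_1+\sqrt M)+1$, and put $R'=5R_1+2|\eta|+\sqrt M$. The unit polydisc about $i\eta$ lies in the domain of $F$, and $\gamma(\im\zeta)\ge1$ on it. Let $Q$ be the set of Euclidean points of the closed polydisc of radius $\frac12$ about $i\eta$. We apply the two-constants theorem to $\log\norm F$ in each coordinate in turn. This gives $\norm F\le\rho^{c_1}$ on the polydisc of radius $\frac12$, where $c_1>0$ depends only on $M$.

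Given $\zeta$ as in the statement, put
\[
w_0=\frac{\varepsilon}{2K|\eta|}\le\frac12,\qquad\zeta'=\frac{\zeta-iw_0\eta}{1-w_0^2}.
\]
Then $|\zeta'|\le R_1$ and $\gamma(\im\zeta')\ge\varepsilon/2$. On the half-disc $\{w=u+iv:u>0,\ |w|<2\}$ consider
\[
Z(w)=(1-w^2)\zeta'+iw\eta .
\]
We have $Z(w_0)=\zeta$, $Z(1)=i\eta$ and $|Z(w)|<R'$. Moreover
\[
\im Z(w)=(1+v^2)\im\zeta'+u\,(\eta-u\im\zeta'-2v\re\zeta').
\]
By superadditivity, $\gamma(\im Z(w))\ge\varepsilon/2+u(\gamma(\eta)-6KR_1)\ge\varepsilon/2$.

So $\log\norm{F\circ Z}$ is subharmonic and non-positive on the half-disc. It is at most $c_1\log\rho$ on a disc about $w=1$ whose radius is independent of $\zeta$ and $\varepsilon$. By Hopf's lemma at $w=0$, the harmonic measure of this disc at $w_0$ is at least $c_2w_0$, for a constant $c_2>0$. Hence $\norm{F(\zeta)}\le\rho^{c_1c_2w_0}$.
\end{proof}

\section{Remarks on ultradistributions}\label{app:ultra}

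Since $k\Delta_k$ is increasing, the spaces $\cJ$ are closed under products and tensor products. They are also closed under affine changes of variables and integration over some of the variables.

By \eqref{eq:sum} there is a summable sequence $b_k>0$, $k\ge0$, with $b_k\,k\Delta_k\to\infty$. Let $f$ be the infinite convolution of the normalized indicator functions of the intervals $[0,b_k]$, as in \cite[\S1.3]{Hor90}. It is non-negative and compactly supported, it has integral one, and $\norm{f^{(k)}}_\infty\le b_0^{-1}\prod_{i=1}^k(2/b_i)$. Hence $f\in\cJ(\bbR)$. Tensor products and rescaling give approximate identities in $\cJ(\bbR^M)$.

The following lemma is a version of the standard construction of boundary values by almost analytic extension; compare \cite[\S3.1]{Hor90} and \cite{PV84}.

\begin{lem}\label{lem:bv}
Let $F$ be moderate and $f\in\cJ(\bbR^M)$. The function $y\mapsto\int F(x+iy)f(x)\,dx$ extends continuously from $\{\gamma>0\}$ to $\{\gamma\ge0\}$. Its value at $y=0$ has norm at most $C'\norm f_s$, where $C'$ and $s$ depend only on $\gamma$, the support of $f$, and the constants in \eqref{eq:moderate}.
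\end{lem}
\begin{proof}
Fix $\eta$ with $\gamma(\eta)=1$, and put $\partial_\eta=\eta\cdot\nabla$. Let $y$ range over a bounded subset of $\{\gamma\ge0\}$. Choose $R$ so that $|x+iy+it\eta|\le R$ for such $y$, for $x$ in the support of $f$, and for $0\le t\le1$. Take $C$ from \eqref{eq:moderate}, put $t_k=C/\Delta_k$, and consider only those $k\ge1$ with $t_k\le1$. Define
\[
I_k(t)=\int F(x+iy+it\eta)\sum_{j<k}\frac{(it\partial_\eta)^jf(x)}{j!}\,dx .
\]
The Cauchy--Riemann equations and an integration by parts give
\[
I_k'(t)=-\frac{t^{k-1}}{(k-1)!}\int F(x+iy+it\eta)\,(i\partial_\eta)^kf(x)\,dx .
\]
For $t\ge t_{k+1}$ we have $\norm{F(x+iy+it\eta)}\le C^{k+1}$. Using $k^k\le e^kk!$, we find
\[
\norm{I_{k+1}(t_{k+1})-I_k(t_k)}\le2C^{k+1}\frac{t_k^k}{k!}\norm{\partial_\eta^kf}_{L^1}\le C_2(C_3s)^k\norm f_s .
\]
Take $s=1/(2C_3)$. Then $I_k(t_k)$ converges uniformly in $y$. Each term is continuous in $y$, so the limit is continuous, and it obeys the stated bound.

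If $\gamma(y)>0$, then $F(x+iy+it\eta)$ is bounded down to $t=0$. The formula for $I_k'$ then shows that $I_k(t_k)-I_k(0)\to0$. So in this case the limit is $\int F(x+iy)f(x)\,dx$.
\end{proof}

\end{document}
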